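\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\EE}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A Stallings theorem for II$_1$ factors]{Derivations, free absorption and a Stallings theorem for II$_1$ factors}
\author{Claude}
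\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separable II$_1$ factor $M$ is a free product of two diffuse algebras if and only if it has a densely defined derivation $\delta$ into $L^2(M)\bar\otimes L^2(M)$ which is not approximately inner and satisfies $1\otimes 1\in\dom\delta^*$. In this case $M\cong M*L(\mathbb F_\infty)$. No further regularity of $\delta$ is needed, and $M$ need not embed into $R^\omega$. In particular, $M\cong M*L(\mathbb F_\infty)$ whenever $M$ is generated by $n\geqslant 2$ self-adjoint elements with finite free Fisher information, and $L(\Gamma)\cong L(\Gamma*\mathbb F_\infty)$ for every countable icc group $\Gamma$ with positive first $\ell^2$-Betti number.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Background}
Stallings' theorem \cite{St68} turns cohomology into a splitting: a finitely generated torsion free group with a non-inner cocycle into its group algebra is either $\mathbb Z$ or a free product. For a II$_1$ factor $M$, the counterparts of such cocycles are the densely defined derivations into the coarse bimodule $L^2(M)\bar\otimes L^2(M)$. They arise from free product decompositions, from cocycles into $\ell^2(\Gamma)$, and from generators with finite free Fisher information in the sense of Voiculescu \cite{Vo98}.

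Derivations have mostly been used to show that $M$ behaves like a free product. Peterson proved that $L(\Gamma)$ is prime if $\beta_1^{(2)}(\Gamma)>0$ \cite{Pe09}, and Dabrowski proved that finite free Fisher information excludes property Gamma \cite{Da10a}. Dabrowski and Ioana \cite{DI16} obtained primeness from any real closable unbounded derivation whose domain contains a non-amenability set. They excluded Cartan subalgebras when the derivation is algebraic or comes from Lipschitz conjugate variables, and conjectured that these restrictions are unnecessary. They also pointed out that all the algebraic examples known to them were essentially free products, which for group algebras is explained by Stallings' theorem \cite[Remark 3.5]{DI16}.

Recently it became clear that II$_1$ factors split more often than groups do. Shlyakhtenko identified Fuchsian group factors with interpolated free group factors \cite{Sh26a}, and OpenAI proved that all non-abelian free group factors are isomorphic \cite{OAI26}. The latter proof and its development in \cite{Sh26b} absorb a free generator by integrating suitable polynomial derivations. Other identifications with free products rest on strong analytic assumptions, such as closeness to a semicircular family \cite{GS14}; see also \cite{Di26} for embeddings under a convexity assumption. The aim of this paper is to deduce a free product decomposition from a derivation which is merely square integrable.

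\subsection{Statement of main results}
Throughout, a derivation on $M$ is a linear map $\delta:M_0\to L^2(M)\bar\otimes L^2(M)$ satisfying the Leibniz rule, where $M_0\subset M$ is a weakly dense unital $*$-subalgebra. It is \emph{approximately inner} if it is a pointwise limit of a net of derivations $x\mapsto x\zeta-\zeta x$. The condition $1\otimes1\in\dom\delta^*$, which is Voiculescu's criterion for closability, says that $(\tau\otimes\tau)\circ\delta$ is bounded for the $L^2$-norm.

We also use an analogue of the almost invariant sets in Stallings' theorem, modelled on the dual systems of \cite{Vo98,Sh05}. A self-adjoint $A\in\mathbb B(L^2(M))$ is a \emph{dual operator} if the $*$-algebra
$$M_A=\{x\in M\mid [A,x]\text{ is Hilbert--Schmidt}\}$$
is weakly dense in $M$. Then $[A,\cdot]$ is a derivation with domain $M_A$. Its kernel is a von Neumann algebra, which we denote by $N_A$.

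\begin{theorem}\label{main}
For a separable II$_1$ factor $M$, the following are equivalent.
\begin{enumerate}
\item There is a derivation $\delta$ on $M$ which is not approximately inner and satisfies $1\otimes1\in\dom\delta^*$.
\item There is a dual operator $A$ such that $[A,\cdot]$ is not approximately inner.
\item $M\cong M*L(\mathbb F_\infty)$.
\item $M$ is a free product of two diffuse tracial von Neumann algebras.
\end{enumerate}
The isomorphism in (3) can be chosen as close as desired to the natural inclusion, in $L^2$-norm, on any finite subset of $M$.
\end{theorem}

The first application is to free probability.

\begin{corollary}\label{fisher}
Let $(M,\tau)$ be generated by $n\geqslant2$ self-adjoint elements with $\Phi^*(X_1,\dots,X_n)<\infty$. Then $M\cong M*L(\mathbb F_\infty)$.
\end{corollary}

This covers the algebra generated by $X_1+\varepsilon S_1,\dots,X_n+\varepsilon S_n$, where $X$ is an arbitrary tuple, $\varepsilon>0$ and $S$ is a semicircular family free from $X$ \cite[Corollary 3.9]{Vo98}. It also covers the $q$-Gaussian factors with $2\leqslant n<\infty$ generators, for all $-1<q<1$ \cite{MS23}. More generally, by \cite{CN22} condition (1) holds if the II$_1$ factor $M$ has a generating tuple of free Stein dimension greater than $1$.

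\begin{corollary}\label{groups}
If $\Gamma$ is a countable icc group with $\beta_1^{(2)}(\Gamma)>0$, then $L(\Gamma)\cong L(\Gamma*\mathbb F_k)$ for all $1\leqslant k\leqslant\infty$.
\end{corollary}

The group may be infinitely presented, and it may be a torsion group. Our next corollary explains the observation of Dabrowski and Ioana recalled above. A finite set $F\subset M$ is a \emph{non-amenability set} if $\|\zeta\|\leqslant C\sum_{x\in F}\|x\zeta-\zeta x\|$ for some $C$ and all $\zeta\in L^2(M)\bar\otimes L^2(M)$.

\begin{corollary}\label{DI}
Let $M$ be a separable II$_1$ factor with an unbounded derivation $\delta$ whose domain contains a non-amenability set. If $1\otimes1\in\dom\delta^*$, then $M\cong M*L(\mathbb F_\infty)$. In particular, every factor satisfying the hypothesis of \cite[Corollary 1.4]{DI16} is a free product.
\end{corollary}

By \cite[Corollary 1.5]{Io15}, none of these factors has a Cartan subalgebra. We do not know whether the condition $1\otimes1\in\dom\delta^*$ can always be weakened to closability; see Remark \ref{closable}.

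The main ingredient of the proof is a general source of automorphisms.

\begin{theorem}\label{auto}
Let $(M,\tau)$ be a separable tracial von Neumann algebra and $A$ a dual operator on $M$. Then the conditional expectation of $M*L(\mathbb F_\infty)$ onto $N_A*L(\mathbb F_\infty)$ is a pointwise weak limit of trace preserving automorphisms of $M*L(\mathbb F_\infty)$.
\end{theorem}

\subsection{Comments on the proofs}
Let $\delta$ be a real derivation and $s$ a semicircular element free from $M$. The vector field $x\mapsto\delta(x)\#s$, $s\mapsto-\delta^*(1\otimes1)$ preserves the trace, and in the algebraic case it integrates to automorphisms of $M*L(\mathbb Z)$ \cite{Vo02,Sh09}. For Lipschitz conjugate variables there is a stochastic substitute \cite{Da14}. If the coefficients are only in $L^2$, approximate solutions have no reason to converge, and the dilation of \cite{Da10b} lives in an algebra which is not known to be a free product.

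We do not solve this equation. Instead, we form the compact semigroup $\cS$ of Markov maps generated by automorphisms and by the expectations onto the algebras $N_A$, after adjoining semicircular elements to $M$. We then define a Fisher information $\Phi$ in which polynomials are replaced by all the Lipschitz functions compatible with $\cS$. Its key property is that an Euler step for the vector field, accompanied by a little semicircular noise, hardly increases $\Phi$. Since $\Phi$ is lower semicontinuous, we can take transfinitely many steps, and so need no lower bound on their size. The result is almost the image of the initial tuple under an element of $\cS$. This makes the almost isometric elements dense in $\cS$, and Theorem \ref{auto} follows by a category argument.

For Theorem \ref{main}, we use long random words and Lindeberg's replacement method to find elements of $M$ which $\cS$ moves close to free semicircular elements, while almost fixing a given finite set. The use of long words to absorb a generator is an idea of \cite{OAI26}, and the final limiting argument is that of \cite{Sh26a,OAI26,Sh26b}. Our treatment of Markov maps as couplings, and of the associated Lipschitz functions, is inspired by free optimal transport \cite{BV01,GJNS22,Je24}.

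\subsection{Organization of the paper}
Section 2 fixes notation and passes from derivations to dual operators. Section 3 introduces $\cS$, and Section 4 the associated Fisher information. Theorem \ref{auto} is proved in Section 5, and the remaining results in Section 6.

\section{Preliminaries}

\subsection{Terminology}
All von Neumann algebras are tracial and all homomorphisms preserve the trace. We write $\|\cdot\|$ for Hilbert space norms, including those of tuples and matrices, and $\|\cdot\|_\infty$ for operator norms.

Put $P^e=P\bar\otimes P^{op}$, with trace $\tau^e$ and involution $\zeta\mapsto\zeta^\star$. For a matrix $B$ over $L^1(P^e)$ put $\Tr B=\sum_j\tau^e(B_{jj})$. We identify $L^2(P^e)$ with $L^2(P)\bar\otimes L^2(P)$, so that $x\zeta y=(x\otimes y)\zeta$. We also identify it with the Hilbert--Schmidt operators on $L^2(P)$, by $\langle\zeta,b\otimes a^*\rangle=\langle\zeta a,b\rangle$. A product of two tensors is always taken in $P^e$.

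A \emph{Markov map} is a unital, trace preserving, completely positive map. We view it as a contraction on $L^2$ and use the weak operator topology. Markov maps form a compact semigroup which is closed under adjoints and has separately continuous multiplication. The vectors on which a Markov map is isometric form the $L^2$-space of its multiplicative domain. We use two standard facts about a semigroup $\mathcal T$ of Hilbert space contractions (see \cite[Chapters 8 and 16]{EFHN15}).
\begin{itemize}
\item The projection onto the fixed vectors lies in the weakly closed convex hull of $\mathcal T$.
\item If $\mathcal T$ is weakly closed, it contains an orthogonal projection on whose range every element of $\mathcal T$ is isometric. Any minimal idempotent has this property.
\end{itemize}

\subsection{Semicircular families}
If $Z$ is a standard semicircular family free from $P$, we write $P[Z]=P*W^*(Z)$. For a single element $s$, the map $a\otimes b\mapsto asb$ extends to an isometry $\zeta\mapsto\zeta\#s$ on $L^2(P^e)$. We call $\zeta$ \emph{real} if $\zeta\#s$ is self-adjoint. The real tensors form a real Hilbert space with complexification $L^2(P^e)$, and are stable under $\star$ and products. For a Markov map $\psi$ of $P$, we denote by $\psi*\id$ the contraction of $L^2(P[Z])$ which applies $\psi$ to each letter from $P$ in a reduced word. It depends continuously on $\psi$.

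We recall the Fock space description of $L^2(P[Z])$ from \cite{Sh99}. This space is the orthogonal sum of its parts of degree $k\geqslant0$, spanned by the Wick products of words $p_0Z_{j_1}p_1\cdots Z_{j_k}p_k$. The free difference quotient $\partial_{Z_j}$ cuts a Wick product at each occurrence of $Z_j$. We write the components of $y$ in degrees $0$ and $1$ as
$$E_Py\qquad\text{and}\qquad\sum_j\alpha_j(y)\#Z_j.$$
A unitary $P$-bimodule map of the degree one part which commutes with the involution extends to an automorphism fixing $P$. It acts in degree $k$ by its $k$-th tensor power over $P$. We call such automorphisms \emph{rotations}. The expectation onto the algebra generated by $P$ and a subfamily of $Z$ acts in the same way, by tensor powers of a projection.

\subsection{Dual operators}
The first part of the next lemma is close to the approximation of unbounded dual systems by bounded ones in \cite{Sh05}.

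\begin{lemma}\label{graph}
Let $\delta:P_0\to L^2(P^e)$ be a derivation with $1\otimes1\in\dom\delta^*$.
\begin{enumerate}
\item $\delta$ is a pointwise limit of derivations $[A+iA',\cdot]$, where $A,A'$ are dual operators with $P_0\subset P_A\cap P_{A'}$.
\item $P_0\otimes P_0\subset\dom\delta^*$. There are finitely many dual operators $A_k$ such that $N=\bigcap_kN_{A_k}$ contains the self-adjoint elements of $\ker\delta$ and is orthogonal to $\delta^*(P_0\otimes P_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\Lambda:P_0\to L^2(P)$ by applying the operator $\delta(x)$ to the vector $1$, that is, $\Lambda x=\delta(x)1$. The Leibniz rule gives $[\Lambda,x]=\delta(x)$ on $P_0$. By assumption $1\in\dom\Lambda^*$. Since
$$\langle\Lambda a,b\rangle=\langle\Lambda(b^*a),1\rangle-\langle\delta(b^*)a,1\rangle,$$
we get $P_0\subset\dom\Lambda^*$. Hence $b\otimes a^*\in\dom\delta^*$ for $a,b\in P_0$, and
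\begin{equation}\label{weakcomm}
\langle y,\delta^*(b\otimes a^*)\rangle=\langle ya,\Lambda^*b\rangle-\langle y\Lambda a,b\rangle,\qquad y\in P.
\end{equation}

Let $Q_t$ be the projection of $L^2(P)\oplus L^2(P)$ onto the closure of the graph of $t\Lambda$, and let $P$ act diagonally. For $x\in P_0$, let $K_x$ be the matrix with $(2,1)$ entry $\delta(x)$ and other entries zero. Then $(1-Q_t)xQ_t=-t(1-Q_t)K_xQ_t$, and therefore
$$t^{-1}[Q_t,x]=(1-Q_t)K_xQ_t-Q_tK_{x^*}^*(1-Q_t).$$
This operator is Hilbert--Schmidt. As $t\to0$ we have $Q_t\to1\oplus0$ strongly, so its $(2,1)$ entry tends to $\delta(x)$ in Hilbert--Schmidt norm. This proves (1).

For (2), let the $A_k$ be the real and imaginary parts of the entries of $Q_1$. By the last formula, $N$ contains the self-adjoint elements of $\ker\delta$. Every $y\in N$ preserves the closed graph of $\Lambda$, so \eqref{weakcomm} vanishes.
\end{proof}

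\section{A semigroup of Markov maps and its Lipschitz functions}

\subsection{The semigroup}
Fix a separable tracial von Neumann algebra $M$. Let $\cM$ be obtained from $M$ by freely adjoining uncountably many semicircular generators, and put $\cH=L^2(\cM)_{sa}$. A \emph{stage} is a subalgebra generated by $M$ and countably many generators. Each countable subset of $L^2(\cM)$ lies in $L^2(P)$ for some stage $P$, and we then say that $P$ contains it. A countable family of distinct generators outside $P$ is \emph{fresh} over $P$. Unless stated otherwise, $Z,Z',W,S,s$ denote families that are fresh over a stage containing everything chosen before them. For a Markov map $\Psi$ of $\cM$, we put $\Psi_P=E_P\Psi|_P$.

\begin{definition}
Let $\cS$ be the closed semigroup of Markov maps of $\cM$ generated by the maps $\psi*\id$, where $\psi$ is either an automorphism of a stage $P$, or the expectation of $P$ onto $N_A$ for a dual operator $A$ on $P$. Let $\cC$ be the closed convex hull of $\cS$.
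\end{definition}

Both $\cS$ and $\cC$ are compact semigroups, closed under adjoints.

\begin{lemma}\label{extend}
Let $P$ be a stage, $S$ be fresh over $P$ and $\Psi\in\cS$.
\begin{enumerate}
\item $E_P\in\cS$.
\item The map $\Psi^S:=(\Psi_P*\id)E_{P[S]}$ belongs to $\cS$.
\item There is $\Psi'\in\cS$ which fixes $S$ and satisfies $\Psi'_{P[S]}=\Psi_P*\id$ and $\|\Psi'x\|=\|\Psi x\|$ for all $x\in L^2(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each finite set of generators outside $P$, take a finitely supported permutation of the generators which fixes $P$ and moves this set off itself. These automorphisms converge to $E_P$.

(2) By continuity, we may assume that $\Psi$ is a finite product of the maps generating $\cS$. Then $\Psi=\psi*\id$ for a Markov map $\psi$ of some stage $P'\supset P$. Conjugating by a permutation that fixes $P$ does not change $\Psi_P$, so we may assume that $S$ is fresh over $P'$. Then $\Psi^S=E_{P[S]}\Psi E_{P[S]}$.

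(3) Choose a stage $P'$ containing $P$ and $\Psi(P)$. After composing $\Psi$ with a permutation that fixes $P$, we may assume that $S$ is fresh over $P'$. Now apply (2) to $P'$.
\end{proof}

For a countable family $T$ in $\cH$, let $\Sigma_T=\{\Psi\in\cS\mid\Psi T=T\}$. Let $\cH_T\subset\cH$ be the space of vectors fixed by $\Sigma_T$, and $e_T\in\cC$ the projection onto it.

\begin{lemma}\label{fixed}
Let $P$ be a stage containing $T$.
\begin{enumerate}
\item $\cH_T\subset L^2(P)$ and $E_P\cH_{(T,S)}=\cH_T$. Hence $e_{(T,S)}=e_T$ on $L^2(P)$.
\item For real $\zeta\in L^2(P^e)$, we have $\zeta\#s\in\cH_{(T,s)}$ if and only if $(\Psi\otimes\Psi)\zeta=\zeta$ for all $\Psi\in\Sigma_T$. In this case, as operators, $\Psi^*\zeta\Psi=\Psi^*\Psi\zeta=\zeta\Psi^*\Psi=\zeta$ for all $\Psi\in\Sigma_T$.
\item If a net $\Psi_i\in\cS$ satisfies $\|\Psi_iy\|\to\|y\|$ for each entry $y$ of $T$, then it does so for all $y\in\cH_T$.
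\end{enumerate}
\end{lemma}

\begin{proof}
We have $E_P\in\Sigma_T$, and $\Psi^S\in\Sigma_{(T,S)}$ whenever $\Psi\in\Sigma_T$. A vector fixed by a compression of a contraction is fixed by the contraction. This gives (1) and the ``only if'' part of (2).

Suppose that $(\Psi\otimes\Psi)\zeta=\zeta$. Then $\zeta\in L^2(N)\bar\otimes L^2(N)$, where $N$ is the multiplicative domain of $\Psi_P$. This gives the operator identities. If moreover $\Psi s=s$, then $\Psi$ is multiplicative on $N[s]$, so it fixes $\zeta\#s$. This proves (2). For (3), note that all limit points of $\Psi_i^*\Psi_i$ belong to $\Sigma_T$.
\end{proof}

The following chain rule is the reason for including dual operators in the definition of $\cS$.

\begin{lemma}\label{vertical}
Let $A$ be a dual operator on a stage $P$, let $x\in(P_A)_{sa}^n$, $\sigma>0$ and $Y=x+\sigma Z$. Let $y\in\cH_Y$ satisfy $E_Py\in P$ and $\alpha_j(y)[A,x_j]\in L^2(P^e)$ for all $j$. Then $E_Py\in P_A$ and
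$$[A,E_Py]=\sigma^{-1}\sum_j\alpha_j(y)[A,x_j].$$
\end{lemma}

\begin{proof}
Define a derivation $\delta$ on the algebra generated by $P_A$ and $Z$ by $\delta(p)=[A,p]$ and $\delta(Z_j)=-\sigma^{-1}[A,x_j]$, where $L^2(P^e)\subset L^2(P[Z]^e)$. For $y$ in this algebra, freeness gives
$$E_{P^e}\delta(y)=[A,E_Py]-\sigma^{-1}\sum_j\alpha_j(y)[A,x_j].$$
Thus, for $a,b\in P_A$, the number $\langle\delta(y),b\otimes a^*\rangle$ equals
$$\langle E_P(y)a,Ab\rangle-\langle Aa,E_P(y)^*b\rangle-\sigma^{-1}\sum_j\tau^e\big((b^*\otimes a)\alpha_j(y)[A,x_j]\big).$$
This expression is continuous in $y\in L^2(P[Z])$. So Lemma \ref{graph} (2) applies, and the algebra $N$ that it provides contains $Y$, because $\delta(Y)=0$. By the definition of $\cS$ we have $\cH_Y\subset L^2(N)$. Hence the expression vanishes for $y\in\cH_Y$.
\end{proof}

\subsection{Lipschitz functions}
For $\Psi\in\cC$ and $T,T'\in\cH^n$ put
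$$|T,T'|_\Psi^2=\|T\|^2+\|T'\|^2-2\langle\Psi T,T'\rangle=\|\Psi T-T'\|^2+\|T\|^2-\|\Psi T\|^2.$$
This is a positive quadratic form in $(T,T')$, and it is continuous and affine in $\Psi$. A map $G:\cH^n\to\cH^k$ is \emph{$\cS$-Lipschitz} with constant $L$ if
$$|G(T),G(T')|_\Psi\leqslant L\,|T,T'|_\Psi\qquad\text{for all }T,T'\in\cH^n\text{ and }\Psi\in\cS.$$
The inequality then holds for all $\Psi\in\cC$. Such maps are Lipschitz, commute with the automorphisms in $\cS$, and satisfy $G(T)\in\cH_T^k$. They are stable under linear combinations and composition.

\begin{lemma}\label{lip}
\begin{enumerate}
\item If $K\subset\cH^n$ is non-empty, closed, convex and $\cS$-invariant, then the nearest point projection $\Pi_K$ is $\cS$-Lipschitz with constant $1$.
\item The values $G(T)$ of $\cS$-Lipschitz maps $G:\cH^n\to\cH$ are dense in $\cH_T$.
\item Let $G$ be $\cS$-Lipschitz and $\sigma\geqslant0$. Then $G_\sigma(T)=E_PG(T+\sigma Z)$, where $P$ contains $T$ and $Z$ is fresh over $P$, defines an $\cS$-Lipschitz map with the same constant. The same holds if $\sigma$ varies with the coordinate.
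\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $a=\Pi_KT$ and $b=\Pi_KT'$. Adding the inequalities $\langle T-a,\Psi^*b-a\rangle\leqslant0$ and $\langle T'-b,\Psi a-b\rangle\leqslant0$, we see that $|a,b|_\Psi^2$ is at most the inner product of $(a,b)$ and $(T,T')$ for the form $|\cdot,\cdot|^2_\Psi$. Now use the Cauchy--Schwarz inequality.

(2) Let $y\in\cH_T$, $\lambda>0$ and $K=\cC(\lambda T,y)$. Let $G(T')$ be the last coordinate of $\Pi_K(\lambda T',0)$. Then $G(T)=\Psi_\lambda y$ for some $\Psi_\lambda\in\cC$ with $\lambda\|\Psi_\lambda T-T\|\leqslant\|y\|$. As $\lambda\to\infty$, every limit point of $\Psi_\lambda$ lies in $\{\Psi\in\cC\mid\Psi T=T\}$. This is a closed face of $\cC$, so by Milman's theorem it is the closed convex hull of $\Sigma_T$. Thus $\Psi_\lambda y\to y$ weakly. This suffices, since the values $G(T)$ form a linear subspace.

(3) We have $G(T+\sigma Z)\in L^2(P[Z])$, and $G$ commutes with permutations of the generators. So $G_\sigma$ is well defined. If $P$ contains $T$ and $T'$, then $\Psi^Z$ commutes with $E_P$, and
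$$|G_\sigma(T),G_\sigma(T')|_\Psi\leqslant|G(T+\sigma Z),G(T'+\sigma Z)|_{\Psi^Z}\leqslant L|T,T'|_\Psi.\qedhere$$
\end{proof}

Put $d(T,T')=\min_{\Psi\in\cS}|T,T'|_\Psi$. This function is $1$-Lipschitz in each variable. Given $T_0\in\cH^n$ and $\mu>0$, let $K=\cC T_0$ and
\begin{equation}\label{U}
U(T)=\tfrac12\|T_0\|^2+\tfrac12\|T\|^2-\max_{a\in K}\big(\langle a,T\rangle-\tfrac\mu2\|a\|^2\big).
\end{equation}
Then $U$ is invariant under the automorphisms in $\cS$, and its gradient $\nabla U(T)=T-\Pi_K(T/\mu)$ is $\cS$-Lipschitz. Moreover,
\begin{gather}
d(T_0,T)^2\leqslant2U(T)\leqslant d(T_0,T)^2+\mu\|T_0\|^2,\label{U1}\\
U(T')\leqslant U(T)+\langle\nabla U(T),T'-T\rangle+\tfrac12\|T'-T\|^2.\label{U2}
\end{gather}

The next lemma allows us to replace the velocity of a flow by its projection onto $\cH_T$.

\begin{lemma}\label{zeno}
Let $(\rho_h)$ be a continuous one-parameter group of automorphisms in $\cS$, with generator $D$. Let $T\in\cH^n$ have entries in $\dom D$, and put $e=e_T$. If $G$ is $\cS$-Lipschitz with constant $L$, then $G(T)\in\dom D$ and
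$$G(T+h\,eDT)=G(T)+h\,eDG(T)+o(h)\qquad\text{as }h\to0.$$
In particular, $\|eDG(T)\|\leqslant L\|eDT\|$.
\end{lemma}

\begin{proof}
The curve $\rho_hG(T)=G(\rho_hT)$ is Lipschitz, so $G(T)\in\dom D$. Fix $m\geqslant1$ and put $B=e\rho_{h/m}e\in\cC$. For $x\in\cH_T\cap\dom D$ and $0\leqslant k\leqslant m$, induction on $k$ gives
$$B^kx=x+\tfrac{kh}m\,eDx+o(h),\qquad(1-e)\rho_{h/m}B^kx=\tfrac hm(1-e)Dx+o(h).$$
Since $\|x\|^2-\|B^mx\|^2=\sum_{k<m}\|(1-e)\rho_{h/m}B^kx\|^2$, we obtain
$$|T,T+h\,eDT|_{B^m}\leqslant m^{-1/2}|h|\,\|DT\|+o(h).$$
Hence $G(T+h\,eDT)$ is within $Lm^{-1/2}|h|\,\|DT\|+o(h)$ of
$$B^mG(T)=G(T)+h\,eDG(T)+o(h).$$
As $m$ is arbitrary, the lemma follows.
\end{proof}

\section{Differential calculus and Fisher information}

\subsection{Smooth functions}
An $\cS$-Lipschitz map $F:\cH^n\to\cH$ is \emph{smooth} if there are maps $\partial_jF:\cH^n\to\cM^e$, bounded in operator norm and continuous in $L^2$, with the following property. For every stage $P$ containing $T$, the tensors $\partial_jF(T)$ are real and belong to $P^e$, and
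\begin{equation}\label{deriv}
F(T+h\,\zeta\#s)=F(T)+h\sum_j\big(\partial_jF(T)\zeta_j\big)\#s+o(h)
\end{equation}
for all real $\zeta\in L^2(P^e)^n$. For a smooth $F:\cH^n\to\cH^k$ we write $\partial F$ for the matrix with $(i,j)$ entry $\partial_jF_i$. Compositions of smooth maps are smooth, with $\partial(F\circ G)=(\partial F\circ G)\,\partial G$.

\begin{lemma}\label{smooth}
Let $G:\cH^n\to\cH$ be $\cS$-Lipschitz with constant $L$, and let $\sigma>0$. Then $G_\sigma$ is smooth and $\partial_jG_\sigma(T)=\sigma^{-1}\alpha_j(G(T+\sigma Z))$. Moreover, $\|\partial_jG_\sigma(T)\|_\infty\leqslant L$, and $\partial G_\sigma$ is $L/\sigma$-Lipschitz in $L^2$.
\end{lemma}

\begin{proof}
Let $y=G(T+\sigma Z)$ and let $\zeta_1,\dots,\zeta_n\in P^e$ be real. The bimodule map given by $Z_j\mapsto\zeta_j\#s$ and $s\mapsto-\sum_j\zeta_j^\star\#Z_j$ is skew-adjoint. Let $\rho_h$ be the rotations of $P[Z,s]$ that it generates. On the degree $k$ part of $L^2(P[Z])$, the map $E_{P[s]}\rho_h$ has norm at most $(C|h|)^k$. Hence
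\begin{align*}
G_\sigma(T+h\sigma\,\zeta\#s)&=E_{P[s]}\rho_h(y)+O(h^2)\\
&=G_\sigma(T)+h\sum_j(\alpha_j(y)\zeta_j)\#s+O(h^2).
\end{align*}
The Lipschitz property gives $\|\alpha_j(y)\zeta\|\leqslant\sigma L\|\zeta\|$ for real $\zeta\in P^e$, hence for all $\zeta\in P^e$. Thus $\|\alpha_j(y)\|_\infty\leqslant\sigma L$, and \eqref{deriv} extends to $\zeta\in L^2(P^e)^n$ by approximation. The last assertion follows from the formula for $\partial_jG_\sigma$.
\end{proof}

Let $P$ contain $T$ and let $Y=T+\sigma Z$ with $\sigma>0$. We denote by $D_j$ the generator of the group of rotations with
$$D_jZ_j=s/\sigma,\qquad D_js=-Z_j/\sigma,$$
which fixes $M$ and the other generators. For smooth $F$ and $\zeta\in L^2(P^e)$ we have
\begin{equation}\label{ibp}
D_jF(Y)=\partial_jF(Y)\#s,\qquad\langle\partial_jF(Y),\zeta\rangle=\sigma^{-1}\langle F(Y),\zeta\#Z_j\rangle.
\end{equation}
The first identity follows from \eqref{deriv}. The second follows by pairing it with $\zeta\#s$, since $D_j$ is skew-adjoint. Both use only the noise in the $j$-th coordinate. They imply that $\partial F_\sigma(T)=E_{P^e}\partial F(Y)$, which tends to $\partial F(T)$ as $\sigma\to0$.

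\subsection{Fisher information}

\begin{definition}
We call $\xi\in\cH^n$ a \emph{score} of $T\in\cH^n$ if $\tau^e(\partial_jF(T))=\langle F(T),\xi_j\rangle$ for all $j$ and all smooth $F:\cH^n\to\cH$. If a score exists, we put $\xi(T)=e_T\xi$ and $\Phi(T)=\|\xi(T)\|^2$. Otherwise we put $\Phi(T)=\infty$.
\end{definition}

The values at $T$ of smooth functions are dense in $\cH_T$, so $\xi(T)$ is the unique score of least norm. If $T_k\to T$, then every weak limit point of $\xi(T_k)$ is a score of $T$. Therefore $\Phi$ is lower semicontinuous, and
\begin{equation}\label{strong}
T_k\to T\ \text{ and }\ \limsup_k\Phi(T_k)\leqslant\Phi(T)<\infty\quad\Longrightarrow\quad\xi(T_k)\to\xi(T).
\end{equation}
By \eqref{ibp}, $Z/\sigma$ is a score of $Y=T+\sigma Z$. If $\Phi(T)<\infty$, then so is $\xi(T)$, because $\tau^e(\partial_jF(Y))=\tau^e(\partial_jF_\sigma(T))$. Thus
\begin{equation}\label{heat}
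\xi(Y)=e_YZ/\sigma=e_Y\xi(T),\qquad\|\xi(T)-\xi(Y)\|^2=\Phi(T)-\Phi(Y).
\end{equation}
In particular $\Phi(Y)\leqslant\Phi(T)$, and $\xi(Y)\to\xi(T)$ as $\sigma\to0$.

\begin{lemma}\label{closed}
If $\Phi(T)<\infty$, then $F(T)\mapsto\partial F(T)$ is a well defined closable operator $\partial$ from $\cH_T$ to the real part of $L^2(P^e)^n$.
\end{lemma}

\begin{proof}
Let $z:\cH^{n+1}\to\cH$ be $\cS$-Lipschitz with constant $L$. By Lemma \ref{fixed} (1), the tuple $e_{(Y,s)}D_j(Y,s)$ has $j$-th entry $s$, last entry $-\xi_j(Y)$, and other entries zero. So \eqref{ibp} and Lemma \ref{zeno} give
$$|\langle\partial_jF(Y)\#s,z(Y,s)\rangle|=|\langle F(Y),D_jz(Y,s)\rangle|\leqslant L(1+\Phi(T))^{1/2}\|F(Y)\|.$$
Letting $\sigma\to0$, we get the same bound with $T$ in place of $Y$. By \eqref{deriv} we have $\partial_jF(T)\#s\in\cH_{(T,s)}$, and the vectors $z(T,s)$ are dense in this space. The lemma follows.
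\end{proof}

The next lemma substitutes for the symmetry of the Hessian of a potential.

\begin{lemma}\label{hessian}
Assume that $\Phi(T)<\infty$ and that the entries of $\xi(T)$ lie in $\dom\bar\partial$. Put $H=\bar\partial\xi(T)$. Then $\Tr(HJH)=0$ for every antisymmetric $J\in\mathbb M_n(\mathbb R)$.
\end{lemma}

\begin{proof}
Let $F:\cH^n\to\cH^n$ be smooth. Let $G=G'_r$, where $G':\cH^n\to\cH^n$ is $\cS$-Lipschitz and $r>0$. The function
$$\dv G:=\Tr\partial G=r^{-1}\langle G'(\,\cdot+rW),W\rangle$$
is Lipschitz. Put $Y=T+\sigma Z$ and $\xi=\xi(Y)$. Let $D$ generate the rotations with $DZ=JZ/\sigma^2$, so that $e_YDY=J\xi$. We apply Lemma \ref{zeno} to $Y$ and to $(Y,W)$. Since $DW=0$, this gives
$$G(Y+hJ\xi)=G(Y)+h\,e_YDG(Y)+o(h),\qquad\dv G(Y+hJ\xi)=\dv G(Y)+o(h).$$
Put $Y_h=Y+hJF(Y)$. The definition of the score, applied to $G\circ(\id+hJF)-G$, reads
$$\dv G(Y_h)-\dv G(Y)+h\Tr\big(\partial G(Y_h)J\,\partial F(Y)\big)=\langle G(Y_h)-G(Y),\xi\rangle.$$
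We divide by $h$ and let $h\to0$. Using $\|Y_h-Y-hJ\xi\|\leqslant C|h|\,\|F(Y)-\xi\|$ and $\|e_YDG(Y)\|\leqslant C$, we obtain
\begin{equation}\label{almostsym}
\big|\Tr\big(\partial G(Y)J\,\partial F(Y)\big)-\langle DG(Y),F(Y)\rangle\big|\leqslant C\|F(Y)-\xi(Y)\|.
\end{equation}
Here the constants depend only on $G$, $J$ and $\Phi(T)$.

On Wick products in $P[Z]$, the operator $E_{P[Z]}D_k^*D_j$ replaces one letter $Z_j$ by $Z_k/\sigma^2$ in all possible ways. Hence $D=\sum_{j,k}J_{jk}E_{P[Z]}D_k^*D_j$ in each degree. By \eqref{ibp},
$$\langle DG(Y),F(Y)\rangle=\sum_{j,k}J_{jk}\langle\partial_jG(Y),\partial_kF(Y)\rangle.$$
We insert this in \eqref{almostsym} and let $\sigma\to0$. Next we let $(F(T),\partial F(T))\to(\xi(T),H)$. With $H_k$ the $k$-th column of $H$, the result is
$$\Tr(\partial G(T)JH)=\sum_{j,k}J_{jk}\langle\partial_jG(T),H_k\rangle.$$
Finally we let $\partial G(T)\to H$, which is possible by the remark after \eqref{ibp}. The right side tends to $\sum_{j,k}J_{jk}\langle H_j,H_k\rangle=0$.
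\end{proof}

\section{Approximate flows and density of automorphisms}

\subsection{Approximate flows}
Fix an antisymmetric $J\in\mathbb M_n(\mathbb R)$. We construct approximate solutions of the equation $\dot T=J\xi(T)$, beginning with a single step.

\begin{lemma}\label{step}
Let $\Phi(T)<\infty$ and $\kappa>0$. There are arbitrarily small $h>0$ for which some $v\in\cH^n_{(T,Z)}$ satisfies
$$\|v-J\xi(T)\|\leqslant\kappa\quad\text{and}\quad\Phi\big(T+hv+\sqrt{\kappa h}\,(Z+Z')\big)\leqslant\Phi(T)+\kappa h.$$
\end{lemma}

\begin{proof}
Put $\xi=\xi(T)$ and $\sigma=\sqrt{\kappa h}$. Let $g:\cH^n\to\cH^n$ be smooth. Let $B$ be an $n\times n$ matrix of real tensors in $L^2(P^e)$ such that $(B_{jk}^\star)_j\in\dom\partial^*$ for each $k$, and denote the image of this vector under $\partial^*$ by $\eta_k$.

\smallskip
\noindent{\bf Claim.} With $R=B-\partial g(T)+h\,\partial g(T)B$, we have
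\begin{equation}\label{basic}
\Phi(T+hg(T)+\sigma Z)\leqslant\|\xi-h\eta\|^2+\frac h\kappa\|R\|^2.
\end{equation}

\noindent{\it Proof of the claim.}
Note that $(1+h\,\partial g(T))(1-hB)+hR=1$. Let $F:\cH^n\to\cH$ be smooth, and put $T_1=T+hg(T)$ and $\tilde F=F_\sigma\circ(\id+hg)$. The chain rule gives
$$\partial F_\sigma(T_1)=\partial\tilde F(T)(1-hB)+h\,\partial F_\sigma(T_1)R.$$
Taking the trace of the $k$-th entry and using \eqref{ibp}, we get
$$\tau^e(\partial_kF(T_1+\sigma Z))=\Big\langle F(T_1+\sigma Z),\ \xi_k-h\eta_k+\frac h\sigma\sum_jR_{jk}^\star\#Z_j\Big\rangle.$$
This exhibits a score of $T_1+\sigma Z$ whose squared norm is the right side of \eqref{basic}.\hfill$\square$

\smallskip
Put $Y=T+\sigma Z$. We distinguish two cases, according to the behaviour of $(\Phi(T)-\Phi(Y))/\sigma^2$ as $\sigma\to0$.

\smallskip
\noindent{\bf Case 1.} The ratio is unbounded.

Choose a smooth $g$ with $\|g(T)-J\xi\|<\kappa$ and put $v=g(Y)$. The claim, applied to $Y$ with $B=0$, gives $\Phi(Y+hv+\sigma Z')\leqslant\Phi(Y)+C\sigma^2$, where $C$ depends only on $g$ and $\kappa$. This is at most $\Phi(T)$ for some arbitrarily small values of $\sigma$.

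\smallskip
\noindent{\bf Case 2.} The ratio is bounded.

By \eqref{heat}, for each small $\sigma$ there is an $\cS$-Lipschitz map $G$ with $\|G(Y)-\xi\|\leqslant C\sigma$, where $C$ does not depend on $\sigma$. Looking at degrees $0$ and $1$, we get $\|G_\sigma(T)-\xi\|\leqslant C\sigma$ and $\|\partial G_\sigma(T)\|\leqslant C$. Hence $\xi\in\dom\bar\partial$. Put $H=\bar\partial\xi$.

By Lemma \ref{closed} we can choose $g$ and $B$ so that $(g(T),\partial g(T),B)$ is as close as we wish to $(J\xi,JH,JH)$. Since $\langle\xi,\eta\rangle=\Tr(HB)$, the right side of \eqref{basic} equals
$$\Phi(T)-2h\Tr(HB)+\frac h\kappa\|B-\partial g(T)\|^2+O(h^2).$$
By Lemma \ref{hessian}, a suitable choice makes this at most $\Phi(T)+\kappa h$ for all small $h$. We take $v=g(T)$, and note that adding $\sigma Z'$ does not increase $\Phi$.
\end{proof}

\begin{proposition}\label{flow}
Let $P$ be a stage containing $T\in\cH^n$, and assume that $\Phi(T)<\infty$. For all $t,\kappa\in(0,1]$ there are a family $S$, fresh over $P$, and $T_{t,\kappa}\in\cH^n_{(T,S)}$ such that:
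\begin{enumerate}
\item $d(T,T_{t,\kappa})\to0$ as $\kappa\to0$;
\item $\limsup_{\kappa\to0}\|T_{t,\kappa}-T-tJ\xi(T)\|=o(t)$ as $t\to0$;
\item if the $i$-th row of $J$ is zero, then the $i$-th entry of $T_{t,\kappa}-T$ tends to $0$ as $\kappa\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We define times $t_\beta\leqslant t$ and tuples $T^\beta$ by transfinite recursion, so that
\begin{equation}\label{euler}
t_\beta=\sum_{\gamma<\beta}h_\gamma,\qquad T^\beta=T+\sum_{\gamma<\beta}h_\gamma v_\gamma+\sum_{\gamma<\beta}\sqrt{\kappa h_\gamma}\,(Z_\gamma+Z_\gamma')
\end{equation}
and $\Phi(T^\beta)\leqslant\Phi(T)+\kappa t_\beta$. If $t_\beta<t$, we apply Lemma \ref{step} to $T^\beta$, with new fresh families $Z_\beta,Z'_\beta$ and with $0<h_\beta\leqslant\min(\kappa,t-t_\beta)$.

At a countable limit ordinal the sums converge. Indeed, the $v_\gamma$ are uniformly bounded, and the terms of the last sum are orthogonal, with total norm at most $\sqrt{2n\kappa t}$. The bound on $\Phi$ persists by lower semicontinuity. There is no uncountable strictly increasing sequence of real numbers, so $t_\beta=t$ for some countable $\beta$. We put $T_{t,\kappa}=T^\beta$ and let $S$ consist of all the generators used. By induction, $T_{t,\kappa}\in\cH^n_{(T,S)}$.

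Assertion (3) is clear from \eqref{euler}. For (2), note that $\|T^\gamma-T\|\leqslant C(t+\sqrt\kappa)$ and $\Phi(T^\gamma)\leqslant\Phi(T)+\kappa$. So \eqref{strong} gives $\sup_\gamma\|\xi(T^\gamma)-\xi(T)\|\to0$ as $t,\kappa\to0$, and (2) follows from \eqref{euler}.

To prove (1), define $U$ by \eqref{U} with $T_0=T$ and $\mu=\kappa$. We claim that
\begin{equation}\label{orth}
\langle\nabla U(T'),J\xi(T')\rangle=0\qquad\text{whenever }\Phi(T')<\infty.
\end{equation}
Indeed, $U(T'+\sigma e^{hJ}Z)$ does not depend on $h$. So for $Y=T'+\sigma Z$ we have $\langle\nabla U(Y),JZ\rangle=0$. Since $\nabla U(Y)\in\cH_Y^n$, this means that $\langle\nabla U(Y),J\xi(Y)\rangle=0$. Letting $\sigma\to0$ proves \eqref{orth}.

The vector $\nabla U(T^\gamma)$ is orthogonal to $Z_\gamma+Z'_\gamma$ and has norm at most $\|T^\gamma\|+\|T\|$. Hence \eqref{U2} and \eqref{orth} give $U(T^{\gamma+1})\leqslant U(T^\gamma)+C\kappa h_\gamma$, with $C$ independent of $\kappa$ and $\gamma$. Summing, we get $U(T_{t,\kappa})\leqslant U(T)+C\kappa$. Now (1) follows from \eqref{U1}.
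\end{proof}

\subsection{Vectors that do not depend on the noise}
Proposition \ref{flow} only gives information through $\cS$-Lipschitz test functions. The next lemma shows that there are enough of them.

\begin{lemma}\label{kernel}
Let $P$ contain $T$, let $Y=T+\sigma Z$ with $\sigma>0$, and let $y\in\cH_Y$ be bounded. Fix $j$. If $\langle y,D_jz(Y,s)\rangle=0$ for every $\cS$-Lipschitz $z:\cH^{n+1}\to\cH$, then $\alpha_j(y)=0$.
\end{lemma}

\begin{proof}
Put $P'=P[Z]$. The operator $\Lambda=\sigma^{-1}(\id\otimes\tau)\partial_{Z_j}$ is a multiple of an annihilation operator, so it is bounded on $L^2(P')$. Let $K=[\Lambda,y]$, extended by zero to $L^2(\cM)$. For $a,b\in P'$ we have
\begin{equation}\label{K}
\langle Ka,b\rangle=-\langle y,D_j(bsa^*)\rangle.
\end{equation}
This holds when $y$ is a Wick product, and both sides are $L^2$-continuous in $y$. Taking $a,b\in P$, we see that it suffices to prove $K=0$.

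For a smooth value $F(Y)$ in place of $y$, the right side of \eqref{K} is the form of the operator $\partial_jF(Y)$. This operator satisfies the identities of Lemma \ref{fixed} (2). Testing on bounded vectors and approximating $y$ by smooth values, we get
$$\Psi^*K\Psi=\Psi^*\Psi K=K\Psi^*\Psi=K\qquad\text{for all }\Psi\in\Sigma_Y.$$

Suppose that $K\neq0$. Choose $a\neq0$ in the range of $K^*$ and put $b=Ka\neq0$. Every $\Psi\in\Sigma_Y$ preserves the norms of $a$ and $b$. Therefore the function
$$f(\Psi)=\operatorname{Re}\langle K\Psi a,\Psi b\rangle,\qquad\Psi\in\cS,$$
is continuous at each point of $\Sigma_Y$, where it equals $\|b\|^2$. Put $Y_r=Y+rW$. As $r\to0$, the sets $\Sigma_{Y_r}$ accumulate only in $\Sigma_Y$. By compactness, there is $r>0$ such that $f\geqslant\|b\|^2/2$ on $\Sigma_{Y_r}$.

Let $P_r$ be the algebra generated by $P$ and $\sigma Z+rW$. The expectation $E_r$ onto $P_r$ is conjugate to $E_{P'}$ by a rotation, so $E_r\in\Sigma_{Y_r}$. In the same way, $\cH_{(Y_r,s)}\subset L^2(P_r[s])$. Let $y_k$ be the degree $k$ component of $y$ and write $D_jy_k=K_k\#s$. Then $\|K_k\|\leqslant\sqrt k\,\|y\|/\sigma$ and
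$$\|E_rK_kE_r\|\leqslant\Big(\frac\sigma{\sqrt{\sigma^2+r^2}}\Big)^{k-1}\|K_k\|.$$
Hence $K'=E_rKE_r=\sum_kE_rK_kE_r$ is Hilbert--Schmidt. For every $\cS$-Lipschitz $z$,
$$\langle K'\#s,z(Y_r,s)\rangle=-\langle y,D_jz(Y_r,s)\rangle=-\langle y,D_jE_{P'[s]}z(Y+rW,s)\rangle=0,$$
where the last equality follows from the hypothesis and Lemma \ref{lip} (3). Thus $K'\#s\perp\cH_{(Y_r,s)}$. By Lemma \ref{fixed} (2), $K'$ is orthogonal to every tensor fixed by $\{\Psi\otimes\Psi\mid\Psi\in\Sigma_{Y_r}\}$.

One such tensor lies in the closed convex hull of the vectors $\Psi b\otimes(\Psi a)^*$, $\Psi\in\Sigma_{Y_r}$. However,
$$\operatorname{Re}\langle K',\Psi b\otimes(\Psi a)^*\rangle=f(E_r\Psi)\geqslant\|b\|^2/2$$
for all these $\Psi$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{auto}}
Let $P$ be a stage and $\mathcal X\subset L^2(P)$. We call a Markov map $\psi$ of $P$ \emph{approximable on $\mathcal X$} if there is a net $\Psi_i\in\cS$ with $(\Psi_i)_P\to\psi$ and $\|\Psi_ix\|\to\|x\|$ for all $x\in\mathcal X$. These maps form a closed set.

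\begin{proposition}\label{expect}
If $A$ is a dual operator on a stage $P$, then $E_{N_A}$ is approximable on $L^2(P)$.
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_n\in P_A$ be self-adjoint, with $x_j\perp N_A$ for $j\leqslant l$ and $x_j\in N_A$ for $j>l$. Elements of these two kinds span $P_A$. Fix $\sigma>0$ and put $Y=x+\sigma Z$ and $P'=P[Z]$. We will find a Markov map $p$ of $P'$, approximable on $Y$, such that
\begin{equation}\label{goal}
pY_j=0\quad(j\leqslant l),\qquad pY_j=Y_j\quad(j>l).
\end{equation}
Since $\|Y_j-x_j\|=\sigma$, and $x$ and $\sigma$ are arbitrary, this implies the proposition.

Fix $j\leqslant l$. The tuple $T=(Y,\sigma s)$ has score $(Z,s)/\sigma$. Let $J$ be the antisymmetric matrix whose only non-zero entries are $J_{j,n+1}=\sigma=-J_{n+1,j}$. Then $J\xi(T)=e_TD_jT$. We apply Proposition \ref{flow} with the stage $P'[s]$, and choose $\Psi_{t,\kappa}\in\cS$ such that $|T,T_{t,\kappa}|_{\Psi_{t,\kappa}}\to0$ as $\kappa\to0$. Let $\Theta_{j,t}$ be the limit of $(\Psi_{t,\kappa})_{P'}$ as $\kappa\to0$ along a fixed ultrafilter. Let $\mathcal T$ be the closed semigroup generated by the identity and all $\Theta_{j,t}$ with $j\leqslant l$ and $0<t\leqslant1$.

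\smallskip
\noindent{\bf Claim 1.} Every element of $\mathcal T$ fixes $Y_{l+1},\dots,Y_n$, preserves $\cH_Y$ and is approximable on $Y$.

\smallskip
\noindent{\it Proof of Claim 1.}
The first assertion follows from Proposition \ref{flow} (3). Fix $j$ and $t$, and let $Y^\kappa$ consist of the first $n$ entries of $T_{t,\kappa}$. These lie in $\cH_{(Y,S)}$ for some $S$ which is fresh over $P'$ and depends on $\kappa$. For $\cS$-Lipschitz $G$, the vector $\Theta_{j,t}G(Y)$ is the weak limit of $E_{P'}G(Y^\kappa)$, which lies in $\cH_Y$ by Lemma \ref{fixed} (1). This gives the second assertion.

For the third, it suffices to show that $\psi\Theta_{j,t}$ is approximable on $Y$ whenever $\psi$ is. Let $\Psi_i$ be a net for $\psi$. For fixed $\kappa$, let $\Psi_i'$ be given by Lemma \ref{extend} (3) for $P'$ and $S$. By Lemma \ref{fixed} (3), $\|\Psi_i'Y^\kappa\|\to\|Y^\kappa\|$. Consider the maps
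$$\Psi'_iE_{P'[S]}\Psi_{t,\kappa}\in\cS.$$
Their compressions to $P'$ are $(\Psi_i)_{P'}(\Psi_{t,\kappa})_{P'}$. We take the limit in $i$ and then let $\kappa\to0$. The compressions tend to $\psi\Theta_{j,t}$. The norms of the images of $Y$ tend to $\|Y\|$, because $\|\Psi_{t,\kappa}Y-Y^\kappa\|\to0$ and $\|Y^\kappa\|\to\|Y\|$.\hfill$\square$

\smallskip
Let $p\in\mathcal T$ be an orthogonal projection on whose range all elements of $\mathcal T$ are isometric. Fix $k\leqslant l$ and put $y=pY_k$. This is a bounded element of $\cH_Y$.

\smallskip
\noindent{\bf Claim 2.} $\alpha_j(y)=0$ for all $j\leqslant l$.

\smallskip
\noindent{\it Proof of Claim 2.}
By Lemma \ref{kernel}, we have to show that $\langle y,D_jz(T)\rangle=0$ for every $\cS$-Lipschitz $z$. The automorphism $s\mapsto-s$ fixes $y$ and conjugates $D_j$ to $-D_j$. So we may assume that $z$ is odd in its last variable. Then $z(T)\perp L^2(P')$.

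Put $y_t=\Theta_{j,t}y$. Since $\|y_t\|=\|y\|$, we have $\Psi_{t,\kappa}y\to y_t$ in norm along the ultrafilter. Also $|z(T),z(T_{t,\kappa})|_{\Psi_{t,\kappa}}\to0$. Therefore
$$0=\langle y,z(T)\rangle=\lim_\kappa\langle y_t,z(T_{t,\kappa})\rangle=t\langle y_t,e_TD_jz(T)\rangle+o(t),$$
where the last equality uses Proposition \ref{flow} (2) and Lemma \ref{zeno}. As $t\to0$, every limit point of $\Theta_{j,t}E_{P'}$ lies in $\Sigma_Y$, so $y_t\to y$ weakly. Since $e_Ty=y$, the claim follows.\hfill$\square$

\smallskip
We now have $\alpha_j(y)[A,x_j]=0$ for all $j$. So Lemma \ref{vertical} gives $E_Py\in N_A$. Hence
$$\|y\|^2=\langle y,Y_k\rangle=\langle E_Py,x_k\rangle+\sigma\tau^e(\alpha_k(y))=0.$$
Together with Claim 1, this proves \eqref{goal}.
\end{proof}

Theorem \ref{auto} is the case $\Psi=E_{N_A}*\id$ of the following result.

\begin{theorem}\label{dense}
Let $\tilde M\cong M*L(\mathbb F_\infty)$ be a stage with infinitely many generators. For every $\Psi\in\cS$, the map $\Psi_{\tilde M}$ is a weak limit of automorphisms of $\tilde M$.
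\end{theorem}

\begin{proof}
Let $\cS_0$ be the set of limits of nets $\Psi_i\in\cS$ such that $\|\Psi_ix\|\to\|x\|$ for all $x\in L^2(\cM)$. It is closed. It is also a semigroup. To approximate $\Psi\Psi'$ by a map which is almost isometric on a finite set $F$, first replace $\Psi'$ by a nearby $\Psi''$ which is almost isometric on $F$. Then replace $\Psi$ by a nearby map which is almost isometric on $\Psi''F$.

Clearly $\cS_0$ contains the automorphisms in $\cS$. Let $A$ be a dual operator on a stage $P$ and let $S$ be fresh over $P$. Apply Lemma \ref{extend} (3) to the net from Proposition \ref{expect}. The compressions of the resulting maps $\Psi_i'$ to $P[S]$ converge to $E_{N_A}*\id$. Every limit point of $\Psi_i'^*\Psi_i'$ fixes $P$ and $S$, hence $P[S]$. As $S$ is arbitrary, $E_{N_A}*\id\in\cS_0$. We conclude that $\cS_0=\cS$.

It follows that $\{\Psi\in\cS\mid\|\Psi x\|>\|x\|-\varepsilon\}$ is open and dense in $\cS$, for all $x$ and $\varepsilon>0$. Since $\cS=\cS^*$, the same holds with $\Psi^*$ in place of $\Psi$.

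Let $\mathcal W_1\subset\cS$ be open and non-empty, and put $P_1=\tilde M$. Inductively, choose increasing stages $P_k$, a dense sequence in each $L^2(P_k)$, and non-empty open sets $\mathcal W_k$ with $\overline{\mathcal W_{k+1}}\subset\mathcal W_k$, such that
$$\min\big(\|E_{P_{k+1}}\Psi x\|,\|E_{P_{k+1}}\Psi^*x\|\big)>\|x\|-1/k\qquad\text{for all }\Psi\in\mathcal W_{k+1}.$$
Here $x$ runs over the first $k$ terms of the first $k$ dense sequences. By compactness there is $\Theta\in\bigcap_k\mathcal W_k$. Let $P_\infty$ be the stage generated by the $P_k$. Both $\Theta$ and $\Theta^*$ map $L^2(P_\infty)$ isometrically into itself. So $\Theta$ restricts to an automorphism of $P_\infty$.

Finally, relabelling the generators gives isomorphisms $P_\infty\cong\tilde M$ which fix $M$ and any prescribed finite set of generators of $\tilde M$. Transporting $\Theta$ by these isomorphisms proves the theorem.
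\end{proof}

\section{Free absorption}

In the first two subsections, $M$ is a II$_1$ factor and $A$ is a dual operator on $M$ such that $[A,\cdot]$ is not approximately inner. Note that $M_A$ is a Banach $*$-algebra for the norm $\|x\|_\infty+\|[A,x]\|$. It therefore contains $e^{ix}$ for all self-adjoint $x\in M_A$. So its unitaries span a dense subspace of $M_A$ and are $L^2$-dense in $\mathcal U(M)$.

\subsection{Random words}
The formula $b(u)=[A,u]u^*$ defines a cocycle on $\mathcal U(M_A)$ for the representation $\pi(u)\zeta=u\zeta u^*$ on $L^2(M^e)$. Choose a finite symmetric set $F\subset\mathcal U(M_A)$ on which $b$ is not a limit of coboundaries. Let $u_1,u_2,\dots$ be independent and uniformly distributed on $F$, and put $g_m=u_1\cdots u_m$. Below, the $m$-th term of a random sequence is a function of $u_1,\dots,u_m$.

A random sequence $(\zeta_m)$ in $L^2(M^e)$ is \emph{tame} if for each $\varepsilon>0$ there is a random sequence $(\zeta'_m)$ in $L^4(M^e)$ with
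$$\sup_m\EE\|\zeta'_m\|_4^4<\infty\qquad\text{and}\qquad\limsup_m\EE\|\zeta_m-\zeta'_m\|^2<\varepsilon.$$
Tameness is preserved under multiplication by uniformly bounded random elements of $M^e$. Let $\cY$ be the real vector space of uniformly bounded random sequences $y=(y_m)$ in $(M_A)_{sa}$ for which $\nabla y_m:=m^{-1/2}[A,y_m]$ is tame. Fix a free ultrafilter $\omega$ and define
$$q_0(y,y')=\lim_\omega\EE\langle y_m,y_m'\rangle,\qquad q_1(y,y')=\lim_\omega\EE\operatorname{Re}\langle\nabla y_m,\nabla y_m'\rangle,\qquad q=q_0+q_1.$$

\begin{lemma}\label{stein}
There is $\lambda>0$ with the following property. For every $\varepsilon>0$, some $w\in\cY$ satisfies $q_0(w,w)=1$, $|\lambda q_1(w,w)-1|\leqslant\varepsilon$ and
$$|q_0(y,w)-\lambda q_1(y,w)|\leqslant\varepsilon\,q(y,y)^{1/2}\qquad\text{for all }y\in\cY.$$
\end{lemma}

\begin{proof}
We use the standard decomposition of a cocycle into a harmonic part and a limit of coboundaries (see e.g.\ \cite{EO18}). For $c:F\to L^2(M^e)$ put
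$$\|c\|^2=\EE\|c(u_1)\|^2,\qquad\bar c=\EE\,c(u_1),\qquad c_m=\sum_{j=1}^m\pi(g_{j-1})c(u_j).$$
If $\bar c=0$, then $(c_m)$ is a martingale and $\EE\|c_m\|^2=m\|c\|^2$. If $c$ is the restriction of a cocycle, then $c_m=c(g_m)$ and $\EE\|c_m\|^2\leqslant m\|c\|^2$. Indeed, for $i<j$ the $i$-th and $j$-th terms have expected inner product $-\langle\bar c,(\EE\pi(u_1))^{j-i-1}\bar c\rangle$, and $1+t+\dots+t^k\geqslant0$ on $[-1,1]$.

Write $b|_F=b'+b''$, where $b''$ is a limit of coboundaries and $b'\neq0$ is orthogonal to the coboundaries. Then $b'$ has mean zero. Since coboundaries are bounded, $\EE\|b''_m\|^2=o(m)$.

Approximate $b'$ by a function $c$ of mean zero with values in the algebraic tensor product $M\otimes M$. Expand $\EE\|c_{m+1}\|_4^4$ in the last increment. The linear terms vanish and the increment is bounded, so
$$\EE\|c_{m+1}\|_4^4\leqslant\EE\|c_m\|_4^4+C(\EE\|c_m\|^2+1).$$
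Thus $\EE\|c_m\|_4^4=O(m^2)$. It follows that $m^{-1/2}b(g_m)$ is tame, so the real and imaginary parts of $(g_m)$ belong to $\cY$.

Fix such a $c$ with $\langle b',c\rangle\neq0$, and define on $\cY$
$$\ell(y)=\lim_\omega\frac1m\,\EE\langle[A,y_m],c_mg_m\rangle.$$
Its complex linear extension takes the value $\langle b',c\rangle$ at $(g_m)$, so $\ell\neq0$. The functional $\ell$ is bounded for $q_1$ by the Cauchy--Schwarz inequality. It is also bounded for $q_0$. Indeed, $c_mg_m$ is a sum of $O(m)$ elementary tensors with uniformly bounded legs, and
$$|\langle[A,y_m],a\otimes a'\rangle|\leqslant2\|A\|_\infty\|a\|_\infty\|a'\|_\infty\|y_m\|.$$

On the Hilbert space associated with $(\cY,q)$, write $q_0=q(B\,\cdot,\cdot)$ with $0\leqslant B\leqslant1$. The non-zero functional $\ell$ vanishes on $\ker B$ and on $\ker(1-B)$. So the spectrum of $B$ contains a point $\beta\in(0,1)$. We take $\lambda=\beta/(1-\beta)$ and let $w\in\cY$ be a normalized approximate eigenvector for $\beta$.
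\end{proof}

\subsection{Replacing semicircular elements}

\begin{proposition}\label{lindeberg}
Let $x\in(M_A)^n_{sa}$ and let $S$ be a $k$-tuple of distinct generators. Then
$$\inf_{X\in M_{sa}^k}d\big((x,S),(x,X)\big)=0.$$
\end{proposition}

\begin{proof}
Fix $\mu,\sigma>0$ and define $U$ by \eqref{U} with $T_0=(x,S)$. For $t\in[0,1]^k$ and $T\in\cH^{n+k}$ put
$$V_t(T)=U\big(T+\sigma Z+(0,\dots,0,\sqrt{t_1}\,W_1,\dots,\sqrt{t_k}\,W_k)\big).$$
The gradient of $V_t$ is of the form $G_\sigma$, where $G$ is $\cS$-Lipschitz with constant $L=1+1/\mu$.

Fix one of the last $k$ coordinates. We write $T+a$ for the result of adding $a$ to this coordinate, and $t+r^2$ for the result of adding $r^2$ to the corresponding entry of $t$. Let $f$ be this coordinate of $G_\sigma$, and let $f'$ be the partial derivative of $f$ in this coordinate, in the sense of \eqref{deriv}. By Lemma \ref{smooth}, $\|f'\|_\infty\leqslant L$ and $f'$ is $L/\sigma$-Lipschitz.

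\smallskip
\noindent{\bf Claim.} There is $C$, depending only on $L$ and $\lambda$, with the following property. Let $0<\varepsilon<1$ and let $r>0$ be small enough. Then for all $t$ with $t,t+r^2\in[0,1]^k$ and all $T\in(M_A)_{sa}^{n+k}$, there is $a\in(M_A)_{sa}$ such that
$$V_t(T+a)\leqslant V_{t+r^2}(T)+C\varepsilon r^2.$$

\noindent{\it Proof of the claim.}
Put $\alpha=f'(T)\in M^e$. By rotation invariance, $V_{t+r^2}(T)=V_t(T+rs)$. So \eqref{ibp} gives
\begin{equation}\label{gauss}
V_{t+r^2}(T)-V_t(T)=\int_0^r\rho\,\tau^e(f'(T+\rho s))\,d\rho=\frac{r^2}2\tau^e(\alpha)+O(r^3).
\end{equation}

Let $w\in\cY$ be given by Lemma \ref{stein}. For $0<\rho\leqslant r$ put
$$y^\rho_m=f(T+\rho w_m)-f(T-\rho w_m).$$
The set $\cC T_0$ is bounded in operator norm, so the elements $f(T\pm\rho w_m)$ are uniformly bounded. By Lemmas \ref{vertical} and \ref{smooth} they belong to $M_A$, and
$$\nabla y_m^\rho=\rho\big(f'(T+\rho w_m)+f'(T-\rho w_m)\big)\nabla w_m+O(m^{-1/2}).$$
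Thus $y^\rho\in\cY$ and $q(y^\rho,y^\rho)\leqslant4L^2\rho^2q(w,w)$.

For $\beta\in M^e$ put $\varphi(\beta)=\lambda\lim_\omega\EE\operatorname{Re}\langle\beta\,\nabla w_m,\nabla w_m\rangle$. The elements $f'(T\pm\rho w_m)-\alpha$ have operator norm at most $2L$ and $L^2$-norm $O(\rho)$. So tameness and H\"older's inequality give $\lambda q_1(y^\rho,w)=2\rho\,\varphi(\alpha)+o(\rho)$, uniformly in $t$ and $T$. By Lemma \ref{stein},
\begin{equation}\label{word}
\begin{aligned}
\lim_\omega\EE\,\frac{V_t(T+rw_m)+V_t(T-rw_m)}2-V_t(T)&=\frac12\int_0^rq_0(y^\rho,w)\,d\rho\\
&\leqslant\frac{r^2}2\varphi(\alpha)+C\varepsilon r^2+o(r^2).
\end{aligned}
\end{equation}
The limit commutes with the integral because the integrands are uniformly Lipschitz in $\rho$.

For $u\in\mathcal U(M_A)$, conjugation by $u$ preserves $\cY$, $q_0$ and $q_1$. So \eqref{word} holds, with the same error terms, when $w$ is replaced by $uwu^*$ and $\alpha$ by $\alpha^u=(u\otimes u^*)^\star\alpha(u\otimes u^*)$.

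The unitaries $u\otimes u^*$ generate the factor $M^e$. Indeed, for every projection $p\in M$ the algebra that they generate contains $p\otimes1-1\otimes p$, hence its positive part $p\otimes(1-p)$. Summing over finer and finer partitions of $p$, we obtain $p\otimes1$, and then $1\otimes p$. By the mean ergodic theorem, $\tau^e(\alpha)1$ lies in the $L^2$-closed convex hull of the $\alpha^u$. By tameness, $\varphi$ is $L^2$-continuous on bounded sets. Since $|\varphi(1)-1|\leqslant\varepsilon$, some $u$ satisfies $\varphi(\alpha^u)\leqslant\tau^e(\alpha)+(L+1)\varepsilon$. Comparing \eqref{gauss} and \eqref{word}, we can take for $a$ one of the values of $\pm r\,uw_mu^*$.\hfill$\square$

\smallskip
Choose $r$ such that $1/r^2$ is an integer. Starting from $T=(x,0)$ and $t=(1,\dots,1)$, we apply the claim $k/r^2$ times, until $t=0$. This yields $X\in M_{sa}^k$ with
$$U((x,X)+\sigma Z)\leqslant U(T_0+\sigma Z)+Ck\varepsilon.$$
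By \eqref{U1},
$$d(T_0,(x,X))\leqslant\sigma\sqrt{n+k}+\big(\sigma^2(n+k)+\mu\|T_0\|^2+2Ck\varepsilon\big)^{1/2}.$$
We let $\varepsilon\to0$ and then $\mu,\sigma\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We need one elementary test.

\begin{lemma}\label{test}
A non-zero derivation which vanishes on a self-adjoint element $x$ without eigenvalues is not approximately inner.
\end{lemma}

\begin{proof}
The element $x\otimes1-1\otimes x\in M^e$ has trivial kernel. So if $x\zeta_i-\zeta_ix\to0$, then $\zeta_i\to0$ in measure. Hence $y\zeta_i-\zeta_iy\to0$ in measure for every $y\in M$.
\end{proof}

(1) $\Rightarrow$ (2). The approximately inner derivations on $M_0$ form a linear space which is closed under pointwise limits. So this follows from Lemma \ref{graph} (1).

(2) $\Rightarrow$ (3). Let $\tilde M\cong M*L(\mathbb F_\infty)$ be a stage with infinitely many generators. We claim that for every finite $F\subset M$, $z\in\tilde M$ and $\varepsilon>0$, there is $\theta\in\operatorname{Aut}(\tilde M)$ such that
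\begin{equation}\label{AAP}
\max_{a\in F}\|\theta(a)-a\|<\varepsilon\qquad\text{and}\qquad\|z-E_{\theta(M)}z\|<\varepsilon.
\end{equation}
By density, we may assume that $F$ consists of the entries of some $x\in(M_A)^n_{sa}$, and that $z=Q(x,S)$ is a polynomial in $x$ and a finite tuple $S$ of generators. By Proposition \ref{lindeberg} and Theorem \ref{dense}, there are a self-adjoint tuple $X$ in $M$ and $\theta\in\operatorname{Aut}(\tilde M)$ such that $\|\theta(x,X)-(x,S)\|$ is as small as we wish. Truncating the entries of $X$ to $[-2,2]$ by functional calculus does not increase this distance. Then $\theta(Q(x,X))$ is close to $z$, which proves \eqref{AAP}.

Property \eqref{AAP} implies (3) and the last assertion of the theorem, by \cite[Proposition 1.1]{Sh26b}. We recall the argument. Let $\mathcal E$ be the closure of $\{\theta|_M\mid\theta\in\operatorname{Aut}(\tilde M)\}$ in the completely metrizable space of embeddings $M\to\tilde M$, with pointwise $L^2$-convergence. The set
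$$\{\phi\in\mathcal E\mid\|z-E_{\phi(M)}z\|<\varepsilon\}$$
is open. It is also dense: approximate $\theta_0|_M$ by $\theta_0\theta|_M$, where $\theta$ is given by \eqref{AAP} for $\theta_0^{-1}(z)$. By Baire's theorem, the surjective embeddings are dense in $\mathcal E$.

(3) $\Rightarrow$ (4) is clear.

(4) $\Rightarrow$ (1). Let $M=M_1*M_2$ with $M_1,M_2$ diffuse. Define $\delta$ on the algebraic free product by $\delta(x)=x\otimes1-1\otimes x$ for $x\in M_1$ and $\delta|_{M_2}=0$. Evaluating on reduced words gives $\tau^e\circ\delta=0$, so $1\otimes1\in\dom\delta^*$. By Lemma \ref{test}, $\delta$ is not approximately inner.\hfill$\square$

\subsection{Proof of Corollary \ref{fisher}}
The $X_i$ are algebraically free and have no eigenvalues \cite{Vo98,MSW17}, and $M$ is a II$_1$ factor \cite{Da10a}. By the definition of $\Phi^*$, the free difference quotient $\delta$ with respect to $X_1$ satisfies $1\otimes1\in\dom\delta^*$. It vanishes on $X_2$, so Lemma \ref{test} and Theorem \ref{main} apply.\hfill$\square$

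\subsection{Proof of Corollary \ref{groups}}
Since $\beta_1^{(2)}(\Gamma)>0$, the group $\Gamma$ is non-amenable and has a non-inner cocycle $b:\Gamma\to\ell^2(\Gamma)$ (see \cite[Section 2]{PT11}). By non-amenability, $b$ is not a limit of coboundaries. Let $V:\ell^2(\Gamma)\to L^2(L(\Gamma)^e)$ be the isometry sending the basis vector at $h$ to $u_h\otimes u_h^*$. It intertwines the regular representation with conjugation. So $\delta(u_g)=V(b(g))u_g$ defines a derivation on $\mathbb C\Gamma$, and $\tau^e\circ\delta=0$. If $\delta$ were approximately inner, then applying $V^*$ would show that $b$ is a limit of coboundaries. Theorem \ref{main} gives $L(\Gamma)\cong L(\Gamma)*L(\mathbb F_\infty)$. Taking free products with $L(\mathbb F_k)$ finishes the proof.\hfill$\square$

\subsection{Proof of Corollary \ref{DI}}
Suppose that $x\zeta_i-\zeta_ix\to\delta(x)$ for all $x$ in the domain of $\delta$. Since the domain contains a non-amenability set, the net $(\zeta_i)$ is Cauchy. Then $\delta$ is inner, hence bounded, which is a contradiction. So Theorem \ref{main} applies.\hfill$\square$

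\begin{remark}\label{closable}
Theorem \ref{main} also applies to any closable derivation $\delta$ which is not approximately inner and takes values in $M\bar\otimes M^{op}$. Indeed, choose $\zeta_k\in\dom\delta^*$ converging to $1\otimes1$. The derivations $\delta_k=\delta(\cdot)\zeta_k^\star$ satisfy $\delta_k^*(1\otimes1)=\delta^*(\zeta_k)$ and converge pointwise to $\delta$, so one of them is not approximately inner. For a general closable derivation, the $\delta_k$ take values only in $L^1(M^e)$, and our proof does not cover that case.
\end{remark}

\end{document}
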